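\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,esint}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage[noabbrev,capitalize,nameinlink]{cleveref}
\newcommand{\rr}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\hh}{\mathbb H}
\newcommand{\bb}{{\bf b}}
\newcommand{\BB}{{\bf B}}
\newcommand{\bg}{{\bf g}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Alg}{\mathscr A}
\newcommand{\En}{\mathscr E}
\newcommand{\Cost}{\mathscr C}
\newcommand{\GK}{\mathscr G_K}
\newcommand{\St}{\mathsf S}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
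\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Renormalization without curvature bounds]{Renormalization of vector fields with integrable deformation in metric measure spaces without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the DiPerna--Lions theory to every compact doubling metric measure space supporting a Poincar\'e inequality. Bounded solutions to the continuity equation are unique and renormalized when the deformation of the vector field is in $L^q$, with $q$ above a finite exponent that depends only on the structural constants of the space. No exponent works for all spaces: for every finite $q$ we construct a Riemannian metric on the three-torus, bi-Lipschitz equivalent to the flat one, and an autonomous divergence-free field with deformation in $L^q$ for which uniqueness fails. For continuous Riemannian metrics the theory holds exactly when $q>1$. On smooth sub-Riemannian manifolds $q=1$ suffices, and the field need not be horizontal. The last result reconciles the semigroup approach of \cite{AT} with the theory of contact vector fields of \cite{ASVV}.
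\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the well-posedness of the continuity equation
\begin{equation}\label{eq:CE}
\partial_t u+\divv(\bb u)=0\qquad\text{in $(0,T)\times X$,}
\end{equation}
when $\bb$ is only weakly differentiable and $X$ is a metric measure space with no lower bound on its curvature. In $\rr^N$, bounded solutions are renormalized when $\bb$ is a Sobolev field \cite{DL}, or a $BV$ field with integrable divergence \cite{A}. It was observed in \cite{CP} that the argument of \cite{DL} only needs the symmetric part of the derivative of $\bb$ to be integrable. This quantity, the \emph{deformation}, is the rate at which $\bb$ changes lengths, so it makes sense without coordinates.

\medskip
Ambrosio and Trevisan \cite{AT} built on it a theory for Dirichlet spaces. Their commutator estimate requires gradient bounds for the heat semigroup, which they deduce from a lower bound on the Ricci curvature. It also requires a quadratic energy, and a \emph{horizontal} field, namely one whose action on functions is controlled by their metric gradient. The equation \eqref{eq:CE} makes sense in much greater generality, see \cite{GH}, but we know of no well-posedness theory of this kind for non-quadratic energies.

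\medskip
The first results of a truly sub-Riemannian nature are due to Ambrosio, Somma, Verzellesi and Vittone \cite{ASVV}. They treat contact fields with horizontal Sobolev regularity in the Heisenberg groups, by group convolution. The extension to Carnot groups is in \cite{SVV}. As shown in \cite[Section 6]{ASVV}, the theory of \cite{AT} says nothing in this setting, because a bound on the deformation forces the contact structure, while nonzero contact fields are not horizontal. The conciliation of the two approaches is left open there.

\medskip
We ask how much geometry is needed for an $L^q$ bound on the deformation to imply uniqueness. The answer is the following.
\begin{itemize}
\item[(i)] On every compact \emph{PI space} (a doubling space with a Poincar\'e inequality) there is a finite $q_X$ such that every $q>q_X$ suffices. The energy need not be quadratic. See \Cref{thm:PI}.
\item[(ii)] The exponent $q_X$ cannot be bounded uniformly, even among Riemannian metrics on $\TT^3$ that are bi-Lipschitz equivalent to the flat one. See \Cref{thm:counter}.
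\item[(iii)] For continuous Riemannian metrics every $q>1$ suffices. The case $q=1$ fails for metrics arbitrarily close to the flat one. See \Cref{thm:PI,thm:counter}.
\item[(iv)] On every smooth sub-Riemannian manifold $q=1$ suffices, for fields that need not be horizontal. See \Cref{thm:SR}.
\end{itemize}
Thus curvature bounds are not needed for a DiPerna--Lions theory to exist, but its range of exponents is not a bi-Lipschitz invariant. Statement (i) covers, for instance, compact sub-Finsler manifolds and compact $CD(K,N)$ spaces. Statement (iv) answers the question of \cite{ASVV} and contains the renormalization theorems of \cite{ASVV,SVV} for bounded solutions. Its hypothesis is weaker than theirs already in $\hh^1$, see \Cref{rem:heis}.

\medskip
The paper is organized as follows. \Cref{sec:prel} fixes the setting and reduces the renormalization property to a single energy identity.

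\medskip
\Cref{sec:PI} proves this identity on PI spaces. We do not use a linear mollification. Instead, $u$ is replaced by the minimizer $v$ of
\[
\frac12\int|v-u|^2+\frac{\eps^p}{p}\int|Dv|^p .
\]
The role of the commutator is then played by the variation of the $p$-energy of $v$ along $\bb$, and it vanishes in the limit by the higher integrability of $\eps|Dv|$.

\medskip
\Cref{sec:SR} treats non-horizontal fields by adapting the semigroup interpolation of \cite{AT}. The derivatives in non-horizontal directions are large, but they never have to be estimated uniformly. \Cref{sec:cons} derives uniqueness and existence.

\medskip
\Cref{sec:counter} contains the counterexamples. Their mechanism resembles plasticity. A metric that is transported by the flow has no deformation, but its ellipticity degenerates with time. We show that any planar incompressible motion can be approximated by one in which most particles carry a transported metric that stays uniformly elliptic, while the deformation is confined to thin layers. Repeating the construction inside the layers makes the $L^q$ norm of the deformation arbitrarily small, with a fixed ellipticity. Mixing then has no cost. The section ends with a comparison with earlier work.

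\section{Preliminaries}\label{sec:prel}

\subsection{Main notation}
We fix $T\in(0,\infty)$. Integrals with no specified domain are taken over the whole space, with respect to its reference measure $\mm$. We write $\|\cdot\|_r$ for the norm of $L^r(\mm)$, and $r'$ for the conjugate exponent of $r$. Matrices are measured with the operator norm, and $\TT^N=\rr^N/\mathbb Z^N$.

\subsection{Vector fields and renormalized solutions}\label{sec:abstract}
Let $(X,\mm)$ be a probability space with $L^1$ separable. Let $\Alg\subseteq L^\infty$ be an algebra that contains the constants and is dense in $L^1$. A \emph{vector field} is a family $\bb=(\bb_t)_{t\in(0,T)}$ of linear maps $\Alg\to L^1$ satisfying the Leibniz rule, with $\bb\varphi\in L^1((0,T)\times X)$ for every $\varphi\in\Alg$. We always assume that there is $\divv\bb\in L^1((0,T)\times X)$ such that, for a.e.\ $t$,
\[
\int\bb_t\varphi=-\int\varphi\divv\bb_t\qquad\text{for every $\varphi\in\Alg$.}
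\]

\begin{definition}[Solutions]\label{def:sol}
A bounded curve $u:[0,T]\to L^\infty$ is a \emph{solution with source} $h\in L^1((0,T)\times X)$ if
\begin{equation}\label{eq:weak}
\int\varphi u_{t_2}-\int\varphi u_{t_1}=\int_{t_1}^{t_2}\!\!\int(u\,\bb\varphi+h\varphi)\,dt\qquad\text{for every $\varphi\in\Alg$ and $t_1<t_2$.}
\end{equation}
We say that $\bb$ has the \emph{renormalization property} if, for every such $u$ and every $\beta\in C^1(\rr)$, the function $\beta(u)$ is a solution with source $\beta'(u)h+(\beta(u)-u\beta'(u))\divv\bb$.
\end{definition}

Every bounded distributional solution has a weakly$^*$ continuous representative satisfying \eqref{eq:weak}. The equation \eqref{eq:CE} corresponds to $h=0$. The transport equation $\partial_tu+\bb u+cu=0$ corresponds to $h=u(\divv\bb-c)$.

\begin{lemma}\label{lem:energy}
Assume that every solution $u$, with any source $h$, satisfies
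\begin{equation}\label{eq:energy}
\int u_{t_2}^2-\int u_{t_1}^2=\int_{t_1}^{t_2}\!\!\int(2uh-u^2\divv\bb)\,dt\qquad\text{for every $t_1<t_2$.}
\end{equation}
Then $\bb$ has the renormalization property.
\end{lemma}
\begin{proof}
If $\varphi\in\Alg$, then $\varphi u$ is a solution with source $\varphi h+u\,\bb\varphi$. The polarization of \eqref{eq:energy}, applied to $u$ and $\varphi u$, says that $u^2$ is a solution with source $2uh-u^2\divv\bb$. Polarizing again, the product of two solutions $u,\tilde u$ is a solution with source $u\tilde h+\tilde uh-u\tilde u\divv\bb$. The constant $1$ is a solution with source $\divv\bb$. Hence the thesis holds when $\beta$ is a polynomial, and then for every $\beta\in C^1(\rr)$ by approximation.
\end{proof}

\subsection{PI spaces and deformation}\label{sec:PIdef}
Fix $p\in(1,\infty)$. A \emph{compact $p$-PI space} is a compact metric space $(X,d)$ with a doubling probability measure $\mm$ such that, for every ball $B$ of radius $\varrho$ and every $f\in W^{1,p}$,
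\[
\fint_B|f-f_B|\le C_P\,\varrho\Big(\fint_{\lambda B}|Df|^p\Big)^{1/p}.
\]
Here $W^{1,p}$ is the Newtonian Sobolev space and $|Df|$ is the minimal $p$-weak upper gradient. We call \emph{structural} any constant that depends only on $p$, $C_P$, $\lambda$ and the doubling constant. We use the following facts, for which a general reference is \cite{BB}.
\begin{itemize}
\item[(P1)] The space $W^{1,p}$ is separable and reflexive, and Lipschitz functions are dense in it \cite{Ch}.
\item[(P2)] There are structural $p_0\in[1,p)$, $\lambda_0$ and $C$ such that $(\fint_B|f-f_B|^p)^{1/p}\le C\varrho\,(\fint_{\lambda_0B}|Df|^{p_0})^{1/p_0}$. This follows from \cite{KZ} and the Sobolev--Poincar\'e inequality.
\item[(P3)] (Gehring's lemma, see \cite{BB,Z}.) Let $0\le f\in L^p$ satisfy $(\fint_Bf^p)^{1/p}\le A(\fint_{2\lambda_0B}f^{p_0})^{1/p_0}$ for every ball $B$. Then $\|f\|_r\le C\|f\|_p$, where $r>p$ and $C$ depend only on $A$ and on the structural constants.
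\end{itemize}

On such a space we take $\Alg=\mathrm{Lip}(X)$. A vector field is \emph{horizontal} if $|\bb_t\varphi|\le|\bb_t||D\varphi|$ for some function $|\bb|\in L^1(0,T;L^{p'})$. In this case $\bb_t$ extends to $W^{1,p}$ by (P1). By bounded approximation, \eqref{eq:weak} holds for $\varphi\in W^{1,p}\cap L^\infty$, and $\int\varphi\,\bb_t\varphi=-\frac12\int\varphi^2\divv\bb_t$ for these $\varphi$.

Set $\En_p(v)=\frac1p\int|Dv|^p$. We write $\ell\in\partial\En_p(v)$ if $\En_p(w)\ge\En_p(v)+\int\ell(w-v)$ for every $w\in W^{1,p}\cap L^\infty$. Thus $-\ell$ is a $p$-Laplacian of $v$.

\begin{definition}[Deformation]\label{def:deformation}
A function $S\ge0$ is a \emph{$p$-deformation bound} for a horizontal field $\bb$ if, for a.e.\ $t$,
\begin{equation}\label{eq:def}
\Big|\int\ell\,\bb_tv\Big|\le\int S_t|Dv|^p\qquad\text{whenever $v\in W^{1,p}\cap L^\infty$ and $\ell\in\partial\En_p(v)\cap L^\infty$.}
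\end{equation}
\end{definition}

\begin{remark}
The integral on the left is the derivative of $\En_p(v)$ along $\bb$. Indeed, if $\bb$ is a smooth field on a Riemannian manifold, comparing $v$ with its compositions with the flow of $\bb$ gives
\[
\int\ell\,\bb v=\int\Big(|\nabla v|^{p-2}\,\nabla^{\rm sym}\bb(\nabla v,\nabla v)-\frac1p|\nabla v|^p\divv\bb\Big).
\]
When $\En_2$ is quadratic, the same formula with $p=2$ is the definition of deformation in \cite{AT}.
\end{remark}

\section{Renormalization on PI spaces}\label{sec:PI}

\begin{theorem}\label{thm:PI}
Let $X$ be a compact $p$-PI space. There is a structural constant $q_X<\infty$ with the following property. If a horizontal vector field $\bb$ has a $p$-deformation bound $S\in L^1(0,T;L^q)$ for some $q>q_X$, then $\bb$ has the renormalization property.

If $X$ is a closed manifold with a continuous Riemannian metric and its normalized volume, and $p=2$, then the conclusion holds for every $q>1$.
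\end{theorem}

\subsection{Regularization}
Extend $\En_p$ by $\infty$ outside $W^{1,p}$, so that it is convex and lower semicontinuous on $L^2$. For $u\in L^\infty$ and $\eps>0$, let $v=v_\eps(u)$ be the minimizer of $\frac12\|w-u\|_2^2+\eps^p\En_p(w)$ among $w\in L^2$, and set
\[
\Phi_\eps(u)\coloneqq\max_{w\in L^2}\Big\{\int uw-\frac12\int w^2-\eps^p\En_p(w)\Big\}
=\frac12\|u\|_2^2-\frac12\|v-u\|_2^2-\eps^p\En_p(v).
\]
The function $\Phi_\eps$ is convex, and $v$ is a subgradient of it at $u$. By truncation and by minimality,
\begin{equation}\label{eq:EL}
\|v\|_\infty\le\|u\|_\infty,\qquad \eps^p\En_p(v)\le\tfrac12\|u\|_\infty^2,\qquad\ell\coloneqq\eps^{-p}(u-v)\in\partial\En_p(v).
\end{equation}
Since Lipschitz functions are dense in $L^2$, the minimum value tends to $0$ with $\eps$. Therefore
\begin{equation}\label{eq:conv}
\|v-u\|_2\to0,\qquad\|\eps|Dv|\|_p\to0,\qquad\Phi_\eps(u)\to\tfrac12\|u\|_2^2\qquad\text{as $\eps\searrow0$.}
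\end{equation}

\begin{lemma}\label{lem:higher}
There are structural constants $r>p$ and $C$ such that
\begin{equation}\label{eq:higher}
\|\eps|Dv_\eps(u)|\|_r\le C\|u\|_\infty^{2/p}\qquad\text{for every $u\in L^\infty$ and $\eps>0$.}
\end{equation}
For a continuous Riemannian metric and $p=2$, \eqref{eq:higher} holds for every $r<\infty$ and all small $\eps$, with $C=C(X,r)$.
\end{lemma}
\begin{proof}
Set $N=\|u\|_\infty$. Fix a ball $B$ of radius $\varrho$, and a $\varrho^{-1}$-Lipschitz cut-off $\zeta$ equal to $1$ on $B$ and to $0$ outside $2B$. Let $c=v_{2B}$ and $w=v-\zeta^p(v-c)$. Then $|Dw|\le(1-\zeta^p)|Dv|+p\zeta^{p-1}|v-c||D\zeta|$, so that by convexity
\[
|Dw|^p\le(1-\zeta^p)|Dv|^p+p^p|v-c|^p|D\zeta|^p .
\]
We test $\ell\in\partial\En_p(v)$ with $w$. Since $|\ell||v-c|\le4N^2\eps^{-p}$ by \eqref{eq:EL}, we get
\[
\int_B|Dv|^p\le p^p\varrho^{-p}\int_{2B}|v-c|^p+4pN^2\eps^{-p}\,\mm(2B).
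\]
By (P2), the function $f=\eps|Dv|+N^{2/p}$ satisfies the assumption of (P3) with a structural $A$. Moreover $\|f\|_p\le CN^{2/p}$ by \eqref{eq:EL}, and \eqref{eq:higher} follows.

In the Riemannian case, $v$ solves in each chart a linear equation in divergence form with continuous coefficients. After rescaling a ball $B$ of radius $\eps$ to unit size, the interior $W^{1,r}$ estimate gives $(\fint_B|\eps Dv|^r)^{1/r}\le C(\|v\|_\infty+\eps^2\|\ell\|_\infty)\le CN$. We conclude by covering $X$ with such balls, with bounded overlap.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $\bb$ be horizontal, let $u$ be a solution with source $h$, and set $v_t=v_\eps(u_t)$. Then $t\mapsto\Phi_\eps(u_t)$ is absolutely continuous, with derivative $\int(u_t\,\bb_tv_t+h_tv_t)$ for a.e.\ $t$.
\end{lemma}
\begin{proof}
By convexity, for every $s,t$,
\begin{equation}\label{eq:convex}
\int(u_t-u_s)v_s\le\Phi_\eps(u_t)-\Phi_\eps(u_s)\le\int(u_t-u_s)v_t .
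\end{equation}
By \eqref{eq:EL} the functions $v_t$ are bounded in $W^{1,p}\cap L^\infty$, so \eqref{eq:weak} gives absolute continuity. Define $\Lambda_t\in(W^{1,p})^*$ by $\Lambda_tw=\int u_t\,\bb_tw$. This dual space is separable by (P1), hence $t\mapsto\Lambda_t$ is Bochner integrable. Let $s$ be a Lebesgue point of $\Lambda$ and of $t\mapsto h_t\in L^1$, at which $\Phi_\eps(u_t)$ is differentiable. By \eqref{eq:weak}, the left hand side of \eqref{eq:convex} has derivative $\Lambda_sv_s+\int h_sv_s$ at $t=s$. The first inequality in \eqref{eq:convex} is an equality at $t=s$, so the two derivatives agree.
\end{proof}

\subsection{Proof of \Cref{thm:PI}}
Let $r$ be as in \Cref{lem:higher} and set $q_X=r/(r-p)$, so that $pq'<r$. In the Riemannian case, given $q>1$, choose any $r>2q'$. Let $u$ be a solution with source $h$. Since $u_t=v_t+\eps^p\ell_t$, \Cref{lem:chain} gives
\[
\frac d{dt}\Phi_\eps(u_t)=\int\Big(h_tv_t-\frac12v_t^2\divv\bb_t\Big)+\eps^p\int\ell_t\,\bb_tv_t .
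\]
By \eqref{eq:def}, the last term is bounded by $\|S_t\|_q\,\|\eps|Dv_t|\|_{pq'}^p$. The second factor is bounded uniformly in $t$ and $\eps$ by \eqref{eq:higher}. For every $t$ it tends to $0$, by interpolation between \eqref{eq:conv} and \eqref{eq:higher}. We integrate in time and let $\eps\searrow0$. By \eqref{eq:EL}, \eqref{eq:conv} and dominated convergence we obtain \eqref{eq:energy}, and \Cref{lem:energy} concludes the proof.\qed

\section{Non-horizontal vector fields}\label{sec:SR}

Let $M$ be a smooth manifold with a smooth positive measure, and let $X_1,\dots,X_k$ be smooth vector fields satisfying H\"ormander's condition. Neither the rank of the distribution nor that of its brackets is assumed to be constant. The cometric is $\Gamma=\sum_iX_i\otimes X_i$, and we write $\Gamma(f,g)=\sum_iX_if\,X_ig$ and $\Gamma(f)=\Gamma(f,f)$. For a locally integrable field $\bb$, the Lie derivative $\Lie_\bb\Gamma$ is a well defined distribution. We understand \Cref{def:sol} locally: test functions are in $C_c^\infty(M)$, and all bounds are required on compact subsets of $M$.

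\begin{theorem}\label{thm:SR}
Let $\bb$ be a time-dependent vector field on $M$ such that
\begin{equation}\label{eq:SRhyp}
\Lie_{\bb_t}\Gamma=\sum_{i,j=1}^kS_{ij}(t,\cdot)\,X_i\otimes X_j,\qquad\text{with}\quad\bb,\ \divv\bb,\ S_{ij}\in L^1_{\rm loc}([0,T]\times M).
\end{equation}
Then $\bb$ has the renormalization property.
\end{theorem}

\begin{remark}\label{rem:heis}
Condition \eqref{eq:SRhyp} encodes at once the contact structure and the integrability of the deformation. If $[\bb,X_i]=\sum_ja_{ij}X_j$, then it holds with $S_{ij}=a_{ij}+a_{ji}$. In $\hh^1$, with the notation of \cite{ASVV}, let $\bb=Y\psi\,X-X\psi\,Y-4\psi\,T$, where $\psi$, $X\psi$ and $Y\psi$ are locally integrable. Then \eqref{eq:SRhyp} asks that $XY\psi$, $YX\psi$ and $(X^2-Y^2)\psi$ be locally integrable. Nothing is asked of $(X^2+Y^2)\psi$. By Ornstein's non-inequality \cite{O}, this is strictly weaker than the second-order horizontal Sobolev regularity assumed in \cite{ASVV}.
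\end{remark}

\subsection{Semigroup regularization}
The main estimate holds in the abstract setting of \Cref{sec:abstract}. Let $P_s$ be a symmetric Markov semigroup with generator $\Delta$ and carr\'e du champ $\Gamma$. Assume that $\Alg$ is a Banach algebra, continuously embedded in $L^\infty$, and that:
\begin{itemize}
\item[(H1)] $P_s$ is bounded from $L^2$ to $\Alg$ for every $s>0$;
\item[(H2)] $\|\sqrt{s\,\Gamma(P_sf)}\|_\infty+\|s\,\Delta P_sf\|_\infty\le C\|f\|_\infty$ for every $s\in(0,1]$;
\item[(H3)] $\|\bb_t\varphi\|_1\le n(t)\|\varphi\|_\Alg$ for some $n\in L^1(0,T)$.
\end{itemize}
Horizontality is replaced by (H1) and (H3), which impose no rate as $s\searrow0$.

\begin{proposition}\label{prop:heat}
Let $u$ be a solution with source $h$. Assume that there are $S\in L^1((0,T)\times X)$ and $R\in L^1(0,T)$ such that, for a.e.\ $t$ and all $f,g\in\{P_su_t:0<s\le1\}$,
\begin{equation}\label{eq:heatdef}
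\Big|\int(\bb_tf\,\Delta g+\bb_tg\,\Delta f)\Big|\le\int S_t\sqrt{\Gamma(f)\Gamma(g)}+R(t).
\end{equation}
Then $u$ satisfies \eqref{eq:energy}.
\end{proposition}
\begin{proof}
Fix $\alpha\in(0,1/2)$. We test \eqref{eq:weak} with $P_\alpha w$, for $w\in L^2$. By (H1) and (H3), $t\mapsto P_\alpha u_t$ is absolutely continuous in $L^2$, and
\begin{equation}\label{eq:heatchain}
\frac d{dt}\,\frac12\|P_\alpha u_t\|_2^2=\int u_t\,\bb_t(P_{2\alpha}u_t)+\int h_tP_{2\alpha}u_t\qquad\text{for a.e.\ $t$.}
\end{equation}
Fix $t$ and omit it from the notation. For $\sigma\in[0,\alpha]$ set $f=P_{\alpha-\sigma}u$, $g=P_{\alpha+\sigma}u$ and $F(\sigma)=\int f\,\bb g$. By (H1), $s\mapsto P_su$ is a $C^1$ curve in $\Alg$ for $s>0$. Hence $F$ is continuous on $[0,\alpha]$ and $C^1$ in its interior. The value $F(\alpha)$ is the first integral in \eqref{eq:heatchain}, while $F(0)=-\frac12\int(P_\alpha u)^2\divv\bb$. By the Leibniz rule,
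\[
F'(\sigma)=\int(f\,\bb\Delta g-\Delta f\,\bb g)=-\int(\bb f\,\Delta g+\bb g\,\Delta f)-\int f\Delta g\divv\bb .
\]
We set $\sigma=\alpha\xi$ and apply \eqref{eq:heatdef}, and then (H2) to $f$. This gives
\[
|F(\alpha)-F(0)|\le C\|u\|_\infty\int_0^1\!\!\int\Big(\frac{S}{\sqrt{1-\xi}}\sqrt{\alpha\,\Gamma(P_{\alpha+\alpha\xi}u)}+|\divv\bb|\,|\alpha\Delta P_{\alpha+\alpha\xi}u|\Big)\,d\xi+\alpha R .
\]
The functions $\sqrt{\alpha\,\Gamma(P_{\alpha+\alpha\xi}u)}$ and $\alpha\Delta P_{\alpha+\alpha\xi}u$ are uniformly bounded by (H2). By the spectral theorem they tend to $0$ in $L^2$ as $\alpha\searrow0$. By dominated convergence, $F(\alpha)-F(0)\to0$ in $L^1(0,T)$. Integrating \eqref{eq:heatchain} and letting $\alpha\searrow0$, we get \eqref{eq:energy}.
\end{proof}

\subsection{Proof of \Cref{thm:SR}}
It suffices to prove \eqref{eq:energy} for solutions supported in a compact subset $K_0$ of a small coordinate ball $V$. Indeed, the proof of \Cref{lem:energy} can then be run with $\varphi u$ and $\varphi_1u$, where $\varphi,\varphi_1\in C^\infty_c(V)$ and $\varphi_1=1$ near $\supp\varphi$.

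We regard a slightly larger ball as a subset of $\TT^N$, and take a cut-off $\chi_1$ supported in it and equal to $1$ on $V$. The fields $\chi_1X_i$ and $(1-\chi_1)\partial_j$ satisfy H\"ormander's condition on $\TT^N$, and their cometric equals $\Gamma$ on $V$. We extend the measure smoothly, and denote by $\Delta$ and $P_s$ the resulting symmetric sub-Laplacian and its semigroup. By \cite{JS}, for every product $X^I$ of $|I|$ generating fields, the heat kernel satisfies
\begin{equation}\label{eq:JS}
|X^I_xp_s(x,y)|\le\frac{C_I\,s^{-|I|/2}}{\mm(B(x,\sqrt s))}\exp\Big(-\frac{d(x,y)^2}{C_Is}\Big)\qquad\text{for $0<s\le1$,}
\end{equation}
where $d$ is the Carnot--Carath\'eodory distance, for which $\mm$ is doubling. This gives (H2), and (H1) holds with $\Alg=C^1(\TT^N)$ by hypoellipticity.

Let $\chi\in C^\infty_c(V)$, $0\le\chi\le1$, be equal to $1$ near $K_0$. Then $u$ is a solution on $\TT^N$ for the field $\tilde\bb=\chi\bb$, which satisfies (H3). For smooth $f$ and $g$,
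\[
\int(\tilde\bb f\,\Delta g+\tilde\bb g\,\Delta f)=\int\Big(\Gamma(f,g)\divv\tilde\bb+\chi\sum_{i,j}S_{ij}X_if\,X_jg-\bb f\,\Gamma(\chi,g)-\bb g\,\Gamma(\chi,f)\Big).
\]
To see this, integrate the identity $\tilde\bb\,\Gamma(f,g)=(\Lie_{\tilde\bb}\Gamma)(df,dg)+\Gamma(\tilde\bb f,g)+\Gamma(f,\tilde\bb g)$, which holds for smooth fields and extends to integrable ones in the sense of distributions. The last two terms are supported in $\supp d\chi$, which has positive distance from $K_0$. Each coordinate derivative is a smooth combination of finitely many $X^I$. Hence \eqref{eq:JS} bounds the full differential of $P_su_t$ on $\supp d\chi$, uniformly in $s$ and $t$. Thus \eqref{eq:heatdef} holds for $\tilde\bb$, with $S=|\divv\tilde\bb|+\chi\sum|S_{ij}|$ and $R(t)=C\int_{\supp\chi}|\bb_t|$. \Cref{prop:heat} concludes the proof.\qed

\section{Consequences of the renormalization property}\label{sec:cons}

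The following statement applies under the assumptions of \Cref{thm:PI}, and under those of \Cref{thm:SR} when $M$ is closed. Its proof is standard.

\begin{theorem}\label{thm:wp}
In the setting of \Cref{sec:abstract}, let $\bb$ have the renormalization property and let $\bar u\in L^\infty$. Then \eqref{eq:CE} has at most one bounded solution with $u_0=\bar u$. If $(\divv\bb)^-\in L^1(0,T;L^\infty)$, such a solution exists. It belongs to $C([0,T];L^2)$, and it is nonnegative if $\bar u$ is.
\end{theorem}
\begin{proof}
For $\beta(z)=\sqrt{z^2+\delta^2}$ one has $|\beta(z)-z\beta'(z)|\le\delta$. Letting $\delta\searrow0$, we see that $\|u_t\|_1$ is constant for every solution of \eqref{eq:CE}. This gives uniqueness and, as $\int u_t$ is constant too, the preservation of the sign. Strong continuity follows from \eqref{eq:energy}.

For existence, let $\varphi\in C^1([0,T])\otimes\Alg$ vanish at $t=T$, and set $L\varphi=\partial_t\varphi+\bb\varphi$. The identity $\frac d{dt}\int\beta(\varphi)=\int(\beta'(\varphi)L\varphi+\beta(\varphi)\divv\bb)$ holds for polynomials, and hence for $\beta$ as above. Gronwall's lemma gives $\|\varphi_0\|_1\le C\|L\varphi\|_{L^1((0,T)\times X)}$. By the Hahn--Banach theorem, the functional $L\varphi\mapsto-\int\bar u\varphi_0$ is represented by a bounded function $u$, which is a distributional solution.
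\end{proof}

On a closed manifold, the principle of \cite{A} then yields existence and uniqueness of the regular Lagrangian flow of $\bb$.

\section{Counterexamples and comparison with earlier results}\label{sec:counter}

\begin{theorem}\label{thm:counter}
For every $q\in[1,\infty)$ there are a Riemannian metric $\bg$ and an autonomous vector field $\BB$ on $\TT^3$, both smooth outside a two-dimensional torus, such that:
\begin{itemize}
\item[(i)] $\bg$ is uniformly comparable to the flat metric, and its volume is the Lebesgue measure;
\item[(ii)] $\BB$ is continuous and divergence-free, and it has unit length;
\item[(iii)] $|\nabla^{\rm sym}\BB|$ belongs to $L^q(\TT^3)$, and it is a $2$-deformation bound for $\BB$ on the whole of $\TT^3$;
\item[(iv)] the continuity equation for $\BB$ has two bounded solutions with the same initial datum, and one of them is not renormalized.
\end{itemize}
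If $q=1$, the metric $\bg$ can be chosen continuous and arbitrarily close to the flat metric in the uniform norm.
\end{theorem}

By (i), $(\TT^3,\bg)$ is a $2$-PI space. So the exponent in \Cref{thm:PI} must depend on the space, and the range $q>1$ for continuous metrics is sharp.

\subsection{Planar motions with small strain}
The construction takes place on $\TT^2$, with a time-dependent metric. Time will become the third coordinate. For $K>1$, let $\GK$ be the set of symmetric $2\times2$ matrices with determinant $1$ and eigenvalues in $[1/K,K]$. For $g\in\GK$ and $\St$ symmetric, set $|\St|_g=|g^{-1/2}\St g^{-1/2}|$.

Let $J$ be a bounded open interval. A pair $(\bb,g)$ on $J\times\TT^2$ is \emph{admissible} if:
\begin{itemize}
\item $\bb$ is smooth and divergence-free, with flow $\phi_t$;
\item $g$ is Borel with values in $\GK$, and $t\mapsto g(t,\phi_t(x))$ is Lipschitz uniformly in $x$;
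\item $\bb=0$ and $g=\Id$ outside a compact set.
\end{itemize}
Denoting by $D_t$ the derivative along trajectories, its \emph{strain} and its \emph{cost} are
\[
\St=D_tg+g\nabla\bb+(\nabla\bb)^Tg,\qquad\Cost_q(\bb,g)=\int_J\int_{\TT^2}|\St|_g^q .
\]
Notice that $\tr(g^{-1}\St)=0$, and that
\begin{equation}\label{eq:pullback}
\partial_t\big(D\phi_t^T\,g(t,\phi_t)\,D\phi_t\big)=D\phi_t^T\,\St(t,\phi_t)\,D\phi_t .
\end{equation}
We can always make $g$ smooth, with an arbitrarily small change of the cost. To do so, mollify $(t,x)\mapsto g(t,\phi_t(x))$ and divide by the square root of the determinant. The result takes values in $\GK$, and the strains converge in $L^q$.

\begin{proposition}\label{prop:free}
Assume one of the following:
\begin{itemize}
\item[(a)] $q=1$, and $K>1$ is arbitrary;
\item[(b)] $q\in[1,\infty)$, and $K$ is a sufficiently large number depending only on $q$.
\end{itemize}
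Let $\bb_0$ be smooth, divergence-free and compactly supported in $J\times\TT^2$, and let $\delta>0$. Then there is a smooth admissible pair with $\|\bb-\bb_0\|_\infty\le\delta$ and $\Cost_q(\bb,g)\le\delta$.
\end{proposition}

In both cases we insert a fine periodic motion in a given one. We write $\nabla^\perp F=(\partial_yF,-\partial_xF)$, and call \emph{flow of $F$} the flow of $\nabla^\perp F$. Let $\bb$ be smooth and divergence-free. Given $I=[t_0,t_0+\tau]$, let $\phi_t$ be the flow of $\bb$ starting at time $t_0$. The \emph{tube} over $U\subseteq\TT^2$ is $\{(t,\phi_t(z)):t\in I,\ z\in U\}$.

Let $F\in C^\infty([0,1]\times\TT^2)$ vanish for $t$ near $0$ and $1$, and let $\theta_t$ be its flow, lifted to $\rr^2$. Given a rotation $R$ and $\eps>0$, set
\[
F^\eps(t,z)=\frac{\eps^2}\tau F\Big(\frac{t-t_0}\tau,\frac{R^{-1}z}\eps\Big),\qquad\theta^\eps_t(z)=\eps R\,\theta_{(t-t_0)/\tau}\Big(\frac{R^{-1}z}\eps\Big),
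\]
so that $\theta^\eps_t$ is the flow of $F^\eps$. We denote by $y(z)\in\TT^1$ the second coordinate of $R^{-1}z/\eps$, and by $|y|$ the distance of $y$ from $0$ in $\TT^1$.

\begin{lemma}\label{lem:insert}
Let $Q'\Subset Q$ be open discs. For small $\eps$ there is a smooth divergence-free field $\bb^\eps$, with flow $\psi_t$, such that:
\begin{itemize}
\item[(1)] $\bb^\eps-\bb$ is $O(\eps)$, and it is compactly supported in the interior of the tube over $Q$;
\item[(2)] $|\nabla\bb^\eps-\nabla\bb|\le\tau^{-1}\|\nabla^2F\|_\infty\sup_{I\times Q}|D\phi_t|^2+O(\eps)$;
\item[(3)] for $z\in Q'$ one has $\psi_t(z)=\phi_t(\theta^\eps_t(z))=\phi_t(z)+O(\eps)$, and
\[
(\nabla\bb^\eps-\nabla\bb)(t,\psi_t(z))=D\phi_t(z)\,\nabla\nabla^\perp F^\eps(t,\theta_t^\eps(z))\,D\phi_t(z)^{-1}+O(\eps).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Take $\chi\in C_c^\infty(Q;[0,1])$ equal to $1$ near $\overline{Q'}$, and set $\bb^\eps=\bb+(\phi_t)_*\nabla^\perp(\chi F^\eps)$. Its flow is the composition of $\phi_t$ with the flow of $\chi F^\eps$. All claims follow from $F^\eps=O(\eps^2)$ and $\nabla F^\eps=O(\eps)$.
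\end{proof}

\subsection{Metrics close to the flat one}
Here the gain comes from the fact that a shear is cheaper in a metric that shortens its direction. We denote by $E$ the matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and set $\vartheta=(1+K^{-2})/2<1$.

\begin{lemma}\label{lem:algebra}
Let $g\in\GK$, and let $\St$ be symmetric with $\tr(g^{-1}\St)=0$. There are $g_1\in\GK$ and a matrix $N=cRER^{-1}$, with $R$ a rotation and $|c|\le K|\St|_g$, such that
\[
gN+N^Tg=\St,\qquad|g_1N+N^Tg_1|_{g_1}\le\vartheta\,|\St|_g .
\]
\end{lemma}
\begin{proof}
Let $a^\perp$ be the rotation of $a$ by $\pi/2$. The matrices $cRER^{-1}$ are those of the form $N=\pm a\otimes a^\perp$, with $|a|^2=|c|$. Since $\det g=1$, for $e=g^{1/2}a$ one has
\[
g^{-1/2}(gN+N^Tg)g^{-1/2}=\pm(e\otimes e^\perp+e^\perp\otimes e),\qquad\text{whence}\quad|gN+N^Tg|_g=\langle ga,a\rangle .
\]
The traceless matrix $g^{-1/2}\St g^{-1/2}$ equals $e\otimes e^\perp+e^\perp\otimes e$ for some $e$ with $|e|^2=|\St|_g$. Replacing $e$ by $e^\perp$ changes the sign of this expression. So both $a=g^{-1/2}e$ and $a=g^{-1/2}e^\perp$ solve the first equation, with opposite signs. The squares of their lengths add up to $|e|^2\tr g^{-1}\le(K+K^{-1})|\St|_g$. We choose the shorter one, and let $g_1$ have eigenvalue $1/K$ in its direction.
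\end{proof}

\begin{proof}[Proof of \Cref{prop:free} in case {\rm(a)}]
Let $(\bb,g)$ be a smooth admissible pair. For all small $\tau$ we build an admissible pair $(\bb',g')$ with
\begin{equation}\label{eq:gain}
\|\bb'-\bb\|_\infty\le\tau,\qquad\Cost_1(\bb',g')\le\vartheta\,\Cost_1(\bb,g)+C\tau .
\end{equation}
Here and below, $C$ depends on $(\bb,g)$ but not on $\tau$. Starting from $(\bb_0,\Id)$, and smoothing $g'$ after each step, finitely many applications of \eqref{eq:gain} prove the statement.

Cover the times at which $(\bb,g)\ne(0,\Id)$ by consecutive intervals $I\subseteq J$ of length $\tau$. For each $I$, choose finitely many disjoint discs $Q$ of radius at most $\tau$, and discs $Q'\Subset Q$. On the tube over $Q$ we have $D\phi_t=\Id+O(\tau)$, and $g$ and $\St$ differ by $O(\tau)$ from their values $g_Q$ and $\St_Q$ at one point. Apply \Cref{lem:algebra} to $g_Q$ and $\St_Q$, obtaining $c,R,N$ and $g_1$.

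Let $\rho\ge0$ be smooth on $\TT^1$, supported in $\{|y|<\tau^2\}$, with $\int\rho=1$. Let $H$ be periodic with $H''=\rho-1$. Let $\kappa\in C_c^\infty((0,1);[0,1])$ satisfy $\int(1-\kappa)\le\tau$. We define $\bb'$ by applying \Cref{lem:insert} in every tube, with $F=\tau c\,\kappa(t)H(y)$. The motion $\theta_t^\eps$ preserves $y(z)$. Hence, along the trajectory of $z\in Q'$,
\[
\nabla\bb'=\nabla\bb+\kappa\,\big(\rho(y(z))-1\big)\big(N+O(\tau)\big)+O(\eps).
\]
We set $g'=g$, except along the trajectories of the points $z\in Q'$ with $|y(z)|<\tau^2$. Along these we set $g'=g_1$ on the smallest time interval containing the support of $\kappa$. In the remaining times of $I$ we join $g_1$ to the values of $g$ at the endpoints of $I$, by paths in $\GK$ of bounded length.

We estimate the new strain $\St'$ for $\eps$ small. If $z\in Q'$ and $|y(z)|\ge\tau^2$, then $\St'=(1-\kappa)\St_Q+O(\tau)$. These points contribute at most $C\tau^2|Q|$ to the cost. The other points of $Q'$ have measure at most $3\tau^2|Q|$, and along their trajectories
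\[
\int_I|\St'|_{g'}\,dt\le\tau\,\rho(y(z))\big(\vartheta|\St_Q|_{g_Q}+C\tau\big)+C .
\]
The mean of $\rho(y(z))$ over $Q'$ tends to $1$ as $\eps\searrow0$. So the tube over $Q'$ costs at most $\tau|Q|(\vartheta|\St_Q|_{g_Q}+C\tau)$.

Outside the tubes over the discs $Q'$, \Cref{lem:insert}(2) bounds $\St'$ by a constant that depends on $\tau$ but not on the discs. We choose the discs, before $\eps$, so that this region has negligible cost. Summing over all tubes gives \eqref{eq:gain}.
\end{proof}

\subsection{Large exponents}
A shear across a layer of width $\eta$ has gradient $1/\eta$, which is too expensive when $q$ is large. The next lemma produces the same slip with gradient $\log(1/\eta)$ in the layer, at the price of a large distortion outside it.

\begin{lemma}\label{lem:slip}
There are absolute constants $a_0,\eta_0,C_0>0$ with the following property. For $\eta\in(0,\eta_0)$ and $|a|\le a_0$ there is $F\in C^\infty([0,1]\times\TT^2)$, vanishing for $t$ near $0$ and $1$, whose flow $\theta_t$ satisfies:
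\begin{itemize}
\item[(1)] $D\theta_1=\Id+aE$ on $\{|y|\ge\eta\}$;
\item[(2)] $|\nabla^2F(t,\theta_t(z))|\le C_0\log(1/\eta)$ for every $t$ and every $z\in\{|y|<\eta\}$;
\item[(3)] $|\nabla^2F|+|D\theta_t|\le C(\eta)$ everywhere, uniformly in $a$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a smooth even function $h$ with $h(0)=0$ and $h(Y)=|Y|/2$ for $|Y|\ge1$. Then
\[
H(y)=\frac{y^2}2-\eta\,h\Big(\frac y\eta\Big),\qquad|y|\le\frac12,
\]
is smooth on $\TT^1$. It satisfies $|H'|\le C$ and $|H(y)|\le C|y|$, and $H''=1$ for $|y|\ge\eta$. The flow of $aH$ is $\Psi^t(x,y)=(x+taH'(y),y)$, so $\Psi^1$ satisfies (1). We reach $\Psi^1$ along a different path.

\smallskip\noindent
{\bf Step 1. Fragmentation.} Fix $\chi\in C^\infty(\TT^1)$ equal to $1$ for $|x|\le1/8$ and to $0$ for $|x|\ge1/4$. Let $\Psi_1^t$ be the flow of $H_1=a\chi(x)H(y)$. Then $\Psi_2^t=(\Psi_1^t)^{-1}\circ\Psi^t$ is the flow of $H_2(t,\cdot)=(a(1-\chi)H)\circ\Psi_1^t$.

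If $a_0$ is small and $t\in[0,1]$, then $\Psi_1^t$ moves $x$ by less than $1/16$, and both $\Psi_i^t$ change $|y|$ by a factor between $1/2$ and $2$. In particular, $H_i$ is supported in $\{|x-x_i|\le7/16\}$, where $x_1=0$ and $x_2=1/2$.

In the variables $(x,Y)=(x,y/\eta)$, the map $\Psi_1^t$ is the flow of $H_1/\eta$. The functions $H/\eta$ and $H_1/\eta$ are bounded in $C^3(\{|Y|\le16\})$, uniformly in $\eta$ and $a$. Therefore
\begin{equation}\label{eq:ki}
H_i(t,x,y)=\eta\,k_i(t,x,y/\eta),\qquad\|k_i(t,\cdot)\|_{C^2(\{|Y|\le8\})}\le C,\qquad i=1,2.
\end{equation}

\smallskip\noindent
{\bf Step 2. Contraction.} Fix $\gamma_i\in C^\infty(\TT^1)$ with $\gamma_i(x)=x_i-x$ for $|x-x_i|\le15/32$. Fix $G_i\in C^\infty(\TT^2)$ equal to $\gamma_i(x)y$ for $|y|\le1/4$. Let $L=\frac12\log(1/\eta)$, and let $\Phi_i$ be the time-one map of $LG_i$. If $\eta_0$ is small, then on the rectangle $\mathcal R_i=\{|x-x_i|<15/32,\ |y|<8\eta\}$ one has
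\[
\Phi_i(x,y)=\big(x_i+\sqrt\eta\,(x-x_i),\ y/\sqrt\eta\big).
\]
By \eqref{eq:ki}, on $\Phi_i(\mathcal R_i)$,
\[
H_i\circ\Phi_i^{-1}=\eta\,k_i\Big(t,\ x_i+\frac{x-x_i}{\sqrt\eta},\ \frac y{\sqrt\eta}\Big),
\]
and this function has bounded Hessian. Near the other points of $\Phi_i(\{|y|<8\eta\})$, the function $H_i\circ\Phi_i^{-1}$ vanishes. So its Hessian is bounded by an absolute constant on the whole of $\Phi_i(\{|y|<8\eta\})$.

\smallskip\noindent
{\bf Step 3. Conclusion.} We have $\Psi^1=\Psi^1_1\circ\Psi^1_2$ and $\Psi_i^1=\Phi_i^{-1}\circ(\Phi_i\circ\Psi_i^1\circ\Phi_i^{-1})\circ\Phi_i$. Accordingly, let $F$ be the concatenation of
\[
LG_2,\quad H_2\circ\Phi_2^{-1},\quad-LG_2,\quad LG_1,\quad H_1\circ\Phi_1^{-1},\quad-LG_1,
\]
each smoothly reparametrized on a sixth of $[0,1]$. Then $\theta_1=\Psi^1$. The Hessians of $\pm LG_i$ are bounded by $CL$ everywhere. During the second and the fifth stage, a point starting from $\{|y|<\eta\}$ lies in $\Phi_i(\{|y|<4\eta\})$, where Step 2 applies. This proves (2). Finally, (3) holds because $F$ depends smoothly on $a\in[-a_0,a_0]$.
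\end{proof}

\begin{proof}[Proof of \Cref{prop:free} in case {\rm(b)}]
Fix $c_0\in(0,\log2)$ with $e^{c_0}-e^{-c_0}\le a_0$. We call \emph{active} a tube of duration $\tau$, over an open set, on which $|\nabla\bb|\le c_0/\tau$. We write $|\mathcal T|$ for the space-time measure of a tube $\mathcal T$.

\smallskip\noindent
{\bf Step 1. Modification of an active tube.} Let $\eta\in(0,\eta_0)$ and $\delta'>0$. We claim that $\bb$ can be changed by at most $\delta'$, in a compact subset of the interior of an active tube $\mathcal T$, so that $\mathcal T$ splits into three tubes for the new field with these properties.
\begin{itemize}
\item The first carries a metric $g$ with values in $\GK$, where $K=K(\eta)$. This metric equals $\Id$ at the initial and final times, and it has cost at most $\delta'$.
\item On the second, the metric $\Id$ has cost at most $\delta'$.
\item The third has measure at most $3\eta|\mathcal T|$, and it is the union of $M$ consecutive active tubes of duration $\tau/M$. Here $M=\lceil C_1\log(1/\eta)\rceil$, and $C_1$ is an absolute constant.
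\end{itemize}

Let $\mathcal T$ be the tube over $U$, and let $t_1=t_0+\tau$. On $U$ we have $|D\phi_t|\le e^{c_0}<2$. Given $\omega>0$, choose finitely many disjoint discs $Q\subseteq U$, and discs $Q'\Subset Q$, with $|U\setminus\bigcup Q'|\le\omega$. We take them so small that on each $Q$ the matrix $D\phi_{t_1}$ is within $\omega$ of its value $A_Q$ at the center.

The singular values $\lambda^{\pm1}$ of $\Id-aE$ satisfy $\lambda-\lambda^{-1}=|a|$. Hence $A_Q=R_1(\Id-aE)R^{-1}$ for some rotations $R_1,R$ and some $|a|\le a_0$. We apply \Cref{lem:insert} in every $Q$, with this $R$ and with $F$ given by \Cref{lem:slip}. We take $\eps$ small.

The first tube is the one over the points $z\in\bigcup Q'$ with $|y(z)|\ge\eta$. For these points $|D\psi_t|\le2C(\eta)$, and by \Cref{lem:slip}(1),
\[
D\psi_{t_1}=A_QR(\Id+aE)R^{-1}+O(\omega)=R_1R^{-1}+O(\omega).
\]
Thus $G=D\psi_{t_1}^TD\psi_{t_1}=\Id+O(\omega)$. We define
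\[
g(t,\psi_t(z))=D\psi_t^{-T}\,G^{(t-t_0)/\tau}\,D\psi_t^{-1}.
\]
This metric equals $\Id$ at times $t_0$ and $t_1$. For $\omega$ small it belongs to $\GK$ with $K=8C(\eta)^2$. By \eqref{eq:pullback}, its strain satisfies $|\St|_g=|\log G|/\tau=O(\omega/\tau)$.

The second tube is the one over $U\setminus\bigcup Q'$. Its base has measure at most $\omega$, and on it $|\nabla\bb^\eps|\le(1+4C(\eta))/\tau$ by \Cref{lem:insert}(2). So the first two costs are at most $\delta'$ if $\omega$ is small.

The third tube is the one over the open set of points $z\in\bigcup Q'$ with $|y(z)|<\eta$, whose measure is at most $3\eta|U|$. On it, $|\nabla\bb^\eps|\le(1+4C_0\log(1/\eta))/\tau\le c_0M/\tau$ by \Cref{lem:insert}(3) and \Cref{lem:slip}(2). Dividing its time interval in $M$ equal parts proves the claim.

\smallskip\noindent
{\bf Step 2. Iteration.} Choose $\eta$, depending only on $q$, such that $3\eta M^q\le1/2$. This fixes $K$. Cover the support of $\bb_0$ by consecutive active tubes over $\TT^2$, contained in $J\times\TT^2$ and of the same duration $\tau_0$. Apply Step 1 to each of them, then to each of the resulting active tubes, and so on for $m$ generations. We choose the numbers $\delta'$ so that their total sum is at most $\delta/4$. Each modification is compactly supported in its own tube. So it affects neither the other tubes of its generation, nor the tubes of the first and second kind already built.

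Let $g$ be the metric of Step 1 on the tubes of the first kind, and $g=\Id$ elsewhere. The resulting pair is admissible, and its ellipticity $K$ does not depend on $m$, because the tubes of the first kind are never modified again. The active tubes of the last generation have total measure at most $(3\eta)^m|J|$, and on them $|\St|_g\le2|\nabla\bb|\le2c_0M^m/\tau_0$. Hence
\[
\Cost_q(\bb,g)\le\frac\delta2+|J|\Big(\frac{2c_0}{\tau_0}\Big)^q(3\eta M^q)^m .
\]
We take $m$ large, and then smooth $g$.
\end{proof}

\subsection{Proof of \Cref{thm:counter}}
We denote by $(s,x)$ the points of $\TT^1\times\TT^2$, with $|s|\le1/2$.

\smallskip\noindent
{\bf Step 1. The metric and the field.} Let $w_j(x)=(-1)^{\lfloor4^jx_1\rfloor}$ for $j$ even, and $w_j(x)=(-1)^{\lfloor4^jx_2\rfloor}$ for $j$ odd. Let $\sigma_1$ shift the variable of $w_j$ by $4^{-j}$ on the set $\{w_{j+1}=-1\}$. Let $\sigma_2$ shift the variable of $w_{j+1}$ by $4^{-j-1}$ on the set $\{w_j=-1\}$. Then $w_j\circ\sigma_1=w_jw_{j+1}$ and $w_j\circ\sigma_1\circ\sigma_2=w_{j+1}$.

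Fix $j_0\ge8$, and set $I_j=(1/j,1/j+2^{-j})$ for $j\ge j_0$. Smoothing the profiles of the two shears, we find a divergence-free field, compactly supported in $I_j\times\TT^2$ and bounded by $C2^{-j}$, whose flow across $I_j$ agrees with $\sigma_1\circ\sigma_2$ outside an arbitrarily small set. We apply \Cref{prop:free} to it. By Gronwall's lemma, the new flow is uniformly close to the old one if $\delta$ is small, and both preserve the measure. We obtain a smooth admissible pair $(\bb,g)$ on $I_j\times\TT^2$, whose flow $\Psi_j$ across $I_j$ satisfies
\begin{equation}\label{eq:stage}
\|w_j\circ\Psi_j-w_{j+1}\|_1\le2^{-j},\qquad\|\bb\|_\infty\le C2^{-j},\qquad\Cost_q(\bb,g)\le2^{-j}.
\end{equation}
For $q>1$ we use case (b), with the same $K$ for all $j$. For $q=1$ we use case (a), with $K=1+2^{-j}$. For the other values of $s$ we set $(\bb,g)=(0,\Id)$, and we define
\[
\BB=\partial_s+\bb,\qquad\bg=ds^2+g(dx-\bb\,ds,\,dx-\bb\,ds).
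\]
These are smooth outside $\Sigma=\{s=0\}$, and (i) and (ii) hold. If $q=1$, then $\bg$ is continuous, and it is close to the flat metric when $j_0$ is large.

\smallskip\noindent
{\bf Step 2. The deformation.} The cometric is $A=\BB\otimes\BB+g^{-1}$, and $|Dv|^2=A(dv,dv)$ a.e. Outside $\Sigma$ one has $\Lie_\BB A=-g^{-1}\St g^{-1}$. Hence $|\nabla^{\rm sym}\BB|=\frac12|\St|_g$, which is in $L^q$ by \eqref{eq:stage}. We must check that no deformation is concentrated on $\Sigma$.

Let $v$ and $\ell$ be as in \eqref{eq:def}, so that $-\divv(A\nabla v)=\ell$. Then $v\in W^{2,2}_{\rm loc}$ outside $\Sigma$, and $\nabla v\in L^r$ for some $r>2$ by Meyers' theorem \cite{M}. Let $\kappa=\kappa(s)$ be smooth and vanish near $0$. Testing the equation with $\kappa\,\BB v$, and using $A(ds)=\BB$, we get
\begin{equation}\label{eq:rellich}
\int\kappa\,\ell\,\BB v=-\frac12\int\kappa\,(\Lie_\BB A)(dv,dv)+\int\kappa'\Big((\BB v)^2-\frac12|Dv|^2\Big).
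\end{equation}
For $n>j_0$, let $\zeta_n(s)$ be a cut-off equal to $1$ for $|s|\le1/n+2^{-n}$ and compactly supported in $\{|s|<1/(n-1)\}$, with $|\zeta_n'|\le Cn^2$. On the support of $\zeta_n'$ the metric is flat and $\BB=\partial_s$. Set $\mathcal J(v)=(\partial_sv)^2-\frac12|\nabla v|^2$. Taking $\kappa=1-\zeta_n$ in \eqref{eq:rellich}, we see that (iii) follows from
\begin{equation}\label{eq:noconc}
\int\zeta_n'\,\mathcal J(v)\to0\qquad\text{as $n\to\infty$.}
\end{equation}

Let $F_n=(A-\Id)\nabla v$ on $\{|s|<1/(n-1)\}$, and $F_n=0$ elsewhere. It vanishes outside $\bigcup_{j\ge n}I_j\times\TT^2$, whose measure is $2^{1-n}$. Hence $\|F_n\|_2\le C2^{-\gamma n}$, with $\gamma=\frac12-\frac1r>0$. Let $v_n$ solve $-\Delta v_n=\divv F_n$ on the flat torus, so that $\|\nabla v_n\|_2\le\|F_n\|_2$. Then $-\Delta(v-v_n)=\ell$ near the support of $\zeta_n$. The flat version of \eqref{eq:rellich} gives
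\[
\int\zeta_n'\,\mathcal J(v-v_n)=\int\zeta_n\,\ell\,\partial_s(v-v_n)\to0,
\]
because the support of $\zeta_n$ shrinks to $\Sigma$. Moreover, $\int|\zeta_n'|\,|\mathcal J(v)-\mathcal J(v-v_n)|\le Cn^22^{-\gamma n}\to0$. This proves \eqref{eq:noconc}.

\smallskip\noindent
{\bf Step 3. Non-uniqueness.} For $s\in(0,1/2)$, let $U$ solve $\partial_sU+\bb\cdot\nabla U=0$ with $U(1/4,\cdot)=w_{j_0}$. Then $|U|=1$, and \eqref{eq:stage} gives $\|U(1/j,\cdot)-w_{j+1}\|_1\le2^{-7}$ for every $j\ge j_0$. Since $\bb$ is bounded, $U(s,\cdot)$ has a weak$^*$ limit $U_0$ as $s\searrow0$. Since $w_j\rightharpoonup0$, we have $\|U_0\|_2^2\le\|U_0\|_1\le2^{-7}$.

Set $U(s,\cdot)=U_0$ for $s\le0$. Then $\divv(U\BB)=0$ in $\{|s|<1/2\}$. As $(\partial_t+\BB)(s-t)=0$, the function
\[
u_t(s,x)=U(s,x)\,\mathbf 1_{(t-1/4,\,t)}(s),\qquad t\in[0,1/4],
\]
is a bounded solution of the continuity equation for $\BB$. The quantity $\|u_t\|_2^2=t+(\frac14-t)\|U_0\|_2^2$ is strictly increasing, so $u$ is not renormalized. Now mollify $\BB$, solve the equation with datum $u_0$, and pass to a weak$^*$ limit. This gives a bounded solution whose $L^2$ norm never exceeds $\|u_0\|_2$, hence one different from $u$.\qed

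\subsection{Comparison with earlier results}
When $p=2$ and the energy is quadratic, a version of \Cref{thm:PI} can also be obtained by combining \cite[Theorem 5.4]{AT} with gradient bounds for the heat semigroup in $L^{2+\eps}$, of the type proved in \cite{AC}. The nonlinear regularization removes both restrictions. The interpolation in \Cref{prop:heat} is the one of \cite{AT}. What is added here is the treatment of non-horizontal fields, and of the endpoint $q=1$, which is not reached in \cite{AT}.

The cascade of mixing stages in the proof of \Cref{thm:counter} goes back to \cite{D}. The iterated layers in case (a) of \Cref{prop:free} are a dynamic relative of the laminates used in \cite{CFM} against Korn's inequality in $L^1$, and in \cite{F} for the sharpness of Meyers' exponent. \Cref{lem:slip} combines the fragmentation of Hamiltonian isotopies \cite{Ba} with the classical fact that conjugation by a hyperbolic map shrinks a shear. A related pinching mechanism for Sobolev flows appears in \cite{ACM}.

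We have not treated unbounded solutions, nor deformations that are only measures. For the latter problem in $\rr^N$, see \cite{ABRV}.

\begin{thebibliography}{99}

\bibitem{ACM} G.~Alberti, G.~Crippa, A.~L.~Mazzucato. Exponential self-similar mixing by incompressible flows. \emph{J. Amer. Math. Soc.} 32 (2019), 445--490.

\bibitem{A} L.~Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. \emph{Invent. Math.} 158 (2004), 227--260.

\bibitem{ABRV} L.~Ambrosio, S.~Bianchini, F.~Renzi, F.~Vitillaro. Non-branching properties of Regular Lagrangian Flows and well posedness of the continuity equation in the class of nonnegative solutions. arXiv:2610.17129.

\bibitem{ASVV} L.~Ambrosio, G.~Somma, S.~Verzellesi, D.~Vittone. Renormalization of contact vector fields with horizontal Sobolev regularity in Heisenberg groups. arXiv:2602.00804.

\bibitem{AT} L.~Ambrosio, D.~Trevisan. Well-posedness of Lagrangian flows and continuity equations in metric measure spaces. \emph{Anal. PDE} 7 (2014), 1179--1234.

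\bibitem{AC} P.~Auscher, T.~Coulhon. Riesz transform on manifolds and Poincar\'e inequalities. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 4 (2005), 531--555.

\bibitem{Ba} A.~Banyaga. Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique. \emph{Comment. Math. Helv.} 53 (1978), 174--227.

\bibitem{BB} A.~Bj\"orn, J.~Bj\"orn. \emph{Nonlinear Potential Theory on Metric Spaces}. EMS Tracts in Mathematics 17, 2011.

\bibitem{CP} I.~Capuzzo Dolcetta, B.~Perthame. On some analogy between different approaches to first order PDE's with nonsmooth coefficients. \emph{Adv. Math. Sci. Appl.} 6 (1996), 689--703.

\bibitem{Ch} J.~Cheeger. Differentiability of Lipschitz functions on metric measure spaces. \emph{Geom. Funct. Anal.} 9 (1999), 428--517.

\bibitem{CFM} S.~Conti, D.~Faraco, F.~Maggi. A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions. \emph{Arch. Ration. Mech. Anal.} 175 (2005), 287--300.

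\bibitem{D} N.~Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs $BV$ en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris} 337 (2003), 249--252.

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989), 511--547.

\bibitem{F} D.~Faraco. Milton's conjecture on the regularity of solutions to isotropic equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003), 889--909.

\bibitem{GH} N.~Gigli, B.-X.~Han. The continuity equation on metric measure spaces. \emph{Calc. Var. Partial Differential Equations} 53 (2015), 149--177.

\bibitem{JS} D.~Jerison, A.~S\'anchez-Calle. Estimates for the heat kernel for a sum of squares of vector fields. \emph{Indiana Univ. Math. J.} 35 (1986), 835--854.

\bibitem{KZ} S.~Keith, X.~Zhong. The Poincar\'e inequality is an open ended condition. \emph{Ann. of Math. (2)} 167 (2008), 575--599.

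\bibitem{M} N.~G.~Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa (3)} 17 (1963), 189--206.

\bibitem{O} D.~Ornstein. A non-inequality for differential operators in the $L_1$ norm. \emph{Arch. Rational Mech. Anal.} 11 (1962), 40--49.

\bibitem{SVV} G.~Somma, S.~Verzellesi, D.~Vittone. Transport and flow for horizontal Sobolev contact velocities in Carnot groups. arXiv:2609.08738.

\bibitem{Z} A.~Zatorska-Goldstein. Very weak solutions of nonlinear subelliptic equations. \emph{Ann. Acad. Sci. Fenn. Math.} 30 (2005), 407--436.

\end{thebibliography}

\end{document}
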